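\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\cal K}}
\newcommand{\eps}{\varepsilon}

\title{Global Weak Solutions of the Compressible Navier--Stokes Equations:\\
Arbitrary anisotropy together with a non-monotone Osgood pressure law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The barotropic compressible Navier--Stokes equations on the torus are shown to have global weak solutions when the viscosity is any elliptic tensor and, at the same time, the pressure is non-monotone up to arbitrarily large densities. The anisotropy need not be small. The pressure needs only a local Osgood modulus of continuity and a lower bound of order $\rho^\gamma$, with $\gamma>12/7$ in three dimensions. No upper bound is imposed on the pressure or on its derivative. We also prove that the Osgood condition is optimal for the compactness of the density.

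\medskip
\noindent{\bf Keywords.} Compressible Navier--Stokes, weak solutions, non-monotone pressure, anisotropic viscosity, Osgood condition, Young measures.
\end{abstract}

\section{Introduction}
The theory of large-data weak solutions for viscous barotropic fluids is due to {\sc P.--L.~Lions} \cite{Li} and to {\sc E.~Feireisl}, {\sc A.~Novotn\'y} and {\sc H.~Petzeltov\'a} \cite{FNP}. It relies on two structural assumptions: the viscous stress is isotropic, and the pressure increases with the density, at least for large densities \cite{Fe}.

{\sc D.~Bresch} and {\sc P.--E.~Jabin} \cite{BJ} relaxed these assumptions one at a time. For isotropic fluids they allow non-monotone pressures with a controlled derivative. For eventually increasing pressures they allow a small anisotropy. Here both assumptions are removed together, with no smallness and no control of the derivative.

The article is organized as follows.
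\begin{itemize}
\item Section \ref{s2} reviews earlier work, Section \ref{s3} states the results and Section \ref{s4} outlines the method.
\item Section \ref{s5} states the stability theorem. It is proved in Section \ref{s7} with the lemmas of Section \ref{s6}.
\item Section \ref{s8} constructs the solutions, and Section \ref{s9} gives the counterexample.
\end{itemize}

\section{Earlier theory and its limitations}\label{s2}
\paragraph{Non-monotone pressure.} Theorem 3.1 of \cite{BJ} treats an isotropic stress under the conditions
\begin{equation}\label{BJ1}
C^{-1}s^\gamma-C\le P(s)\le Cs^\gamma+C,\qquad |P'(s)|\le Cs^{\tilde\gamma-1},\qquad
\gamma>\big(\max(2,\tilde\gamma)+1\big)\frac d{d+2}.
\end{equation}
For $d=3$ this requires at least $\gamma>9/5$. The proof uses the pointwise relation between $\div u$ and $P(\rho)$ given by the effective flux. Pressures that also depend on $(t,x)$ are treated in \cite{BJW}.

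\paragraph{Anisotropic stress.} Without isotropy, that relation is non-local. Theorem 3.2 of \cite{BJ} handles a small perturbation of an isotropic tensor, for $P'(s)$ comparable to $s^{\gamma-1}$ at infinity. For $d=3$ it requires $\gamma>2+\sqrt{10}/2$. {\sc D.~Bresch} and {\sc C.~Burtea} removed the smallness for the Stokes system \cite{BB1} and for steady flows \cite{BB2}, with $P=a\rho^\gamma$. They measure oscillations by the defect of the potential energy, which is convex in that case.

\paragraph{Low exponents.} For an isotropic stress, $P=a\rho^\gamma$ and $d=3$, recent preprints reach $\gamma>4/3$ \cite{HPZ} and $\gamma>9/8$ \cite{LZ}. Both identify the pressure by monotonicity.

\section{Equations and main results}\label{s3}
\subsection{Statements}
Let $d\ge2$, $\Pi^d=\R^d/{\mathbb Z}^d$ and $Q_T=(0,T)\times\Pi^d$, where $T>0$ is arbitrary. Given $f\in L^\infty(Q_T)$, consider
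\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\\
&\partial_t(\rho u)+\div(\rho u\otimes u)-\div(\A(t)\nabla u)+\nabla P(\rho)=\rho f.
\end{aligned}\right.
\end{equation}
The viscosity $\A(t)$ is a linear map on $d\times d$ matrices, Lipschitz in $t$ and not necessarily symmetric. We assume that for some $\kappa>0$
\begin{equation}\label{A}
\A(t)(\eta\otimes\xi):(\eta\otimes\xi)\ge\kappa|\eta|^2|\xi|^2\qquad\hbox{for all }\eta,\xi\in\R^d.
\end{equation}

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes exactly at $0$. It is an \emph{Osgood modulus} if $\int_0^1ds/\omega(s)=\infty$. We assume
\begin{equation}\label{P1}
\begin{gathered}
P\hbox{ is continuous and bounded below on }[0,\infty),\\
\hbox{and has an Osgood modulus of continuity on each compact subset of }(0,\infty).
\end{gathered}
\end{equation}
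Adding a constant, we always take $P\ge0$. The potential energy $W(s)=s\int_1^sP(z)z^{-2}dz$ extends continuously to $s=0$. The only growth condition is
\begin{equation}\label{P2}
W(s)\ge C^{-1}s^\gamma-C,\qquad\hbox{and if $\gamma<2$, also}\quad P(s)\ge C^{-1}s^\gamma-C.
\end{equation}
The initial data satisfy $\rho_0\ge0$, $\int\rho_0>0$, $m_0=0$ on $\{\rho_0=0\}$, and
\begin{equation}\label{data}
E_0=\int_{\Pi^d}\Big(\frac{|m_0|^2}{2\rho_0}+W(\rho_0)\Big)dx<\infty.
\end{equation}
Let ${\cal B}$ be the set of $b\in C^1([0,\infty))$ that are constant for large $s$.

\begin{defi}
A \emph{weak solution} is a pair $0\le\rho\in L^\infty_tL^\gamma_x$, $u\in L^2_tH^1_x$, with $\rho|u|^2\in L^\infty_tL^1_x$ and $P(\rho)\in L^1(Q_T)$, that has the following properties. It solves \eqref{NS} in distributions with initial data $(\rho_0,m_0)$. For every $b\in{\cal B}$,
\begin{equation}\label{ren}
\partial_tb(\rho)+\div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\div u=0,\qquad b(\rho)|_{t=0}=b(\rho_0).
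\end{equation}
For almost every $t$,
\[
\int_{\Pi^d}\Big(\frac{\rho|u|^2}2+W(\rho)\Big)(t)+\int_0^t\!\!\int_{\Pi^d}\A\nabla u:\nabla u\le E_0+\int_0^t\!\!\int_{\Pi^d}\rho f\cdot u.
\]
\end{defi}

\begin{theorem}\label{main}
Assume \eqref{A}--\eqref{data}, with
\[
\gamma>\frac32\ \hbox{ if }d=2,\qquad\gamma>\frac{12}7\ \hbox{ if }d=3,\qquad\gamma>\frac d2\ \hbox{ if }d\ge4.
\]
Then \eqref{NS} has a weak solution on $Q_T$, and $\rho\in L^2(Q_T)$.
\end{theorem}

The proof rests on a compactness result for the density, Theorem \ref{stab}. The next theorem shows that this compactness fails for every modulus that is not Osgood.

\begin{theorem}\label{sharp}
Let $\omega$ be a modulus with $\int_0^1ds/\omega(s)<\infty$, let $\gamma>1$, and let $\A\nabla u=\nabla u+\nabla u^T$. There are a pressure satisfying \eqref{P2}, with modulus $C_I\,\omega$ on each bounded interval $I$, and weak solutions $(\rho_k,u_k)$ with forces $f_k$ and $2/3\le\rho_k\le2$, such that
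\[
\rho_k(0)\to1,\qquad u_k(0)\to0,\qquad f_k\to0\qquad\hbox{uniformly},
\]
while no subsequence of $\rho_k$ converges strongly in $L^1(Q_T)$.
\end{theorem}

\subsection{Comments and comparison with previous results}
\noindent{\it I) Pressure laws.} Compared with \eqref{BJ1}, the upper bound on $P$ and the bound on $P'$ disappear. Lipschitz continuity is weakened to the Osgood condition, and $9/5$ is lowered to $12/7$. For $\gamma\ge2$ the pressure may even return to zero infinitely often. For example, $s^{7/4}(2+\sin e^s)$, $s^2\sin^2s$ and $e^s\sin^2s$ are admissible when $d=3$.

\smallskip
\noindent{\it II) Stress tensors.} Each of these laws may be combined with any tensor satisfying \eqref{A}. This includes the operator $\mu_h\Delta_hu+\mu_z\partial_z^2u+\lambda\nabla\div u$ for all $\mu_h,\mu_z>0$ and $\lambda\ge0$.

\smallskip
\noindent{\it III) What is not proved.} We do not reach the whole range $\gamma>d/2$ when $d=2,3$. Theorem \ref{stab} reduces that range to the single property $\rho\in L^2(Q_T)$. Also, Theorem \ref{sharp} disproves compactness for non-Osgood laws; it does not disprove existence.

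\section{Sketch of the compactness method}\label{s4}
Oscillations of the density are described by a Young measure. We first show that the \emph{variance} of the pressure is integrable, although the pressure itself is only in $L^1$. This is a stronger form of Feireisl's bound on the oscillation defect measure \cite{FNP}. It places the fluctuations in $L^2$, where the non-local operator linking $\div u$ to $P(\rho)$ is positive.

We then use two entropies. The first is convex and measures small oscillations around the limit density. The second is the potential energy of the high-density tail of $P$, an idea suggested by \cite{BB1}. It need not be convex, because it is nonnegative and vanishes near the limit density. Its dissipation absorbs the non-local action of the tail on the first entropy. A nonlinear combination of the two then obeys an Osgood inequality.

This argument works while the limit density stays in a compact subset of $(0,\infty)$. The bound $\rho\in L^2$ shows that little mass crosses the ends of a large such set.

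\section{Stability result}\label{s5}
To cover the approximate systems as well, put $\A_0\nabla u=\nabla u+\nabla u^T$ and
\begin{equation}\label{Ak}
\A_k=\A_0+e^{\eps_k\Delta}(\A-\A_0),\qquad \eps_k\ge0,\quad\eps_k\to0.
\end{equation}
The choice $\eps_k=0$ gives $\A_k=\A$. On each Fourier mode, $\A_k$ is a convex combination of $\A_0$ and $\A$. It therefore satisfies \eqref{A} with the constant $\min(\kappa,1)$.

\begin{theorem}\label{stab}
Let $\gamma>d/2$ and assume \eqref{A}, \eqref{P1}, \eqref{data}. Let $P_k\ge0$ be continuous, with $P_k\to P$ locally uniformly on $[0,\infty)$ and potential energies $W_k\ge C^{-1}s^\gamma-C$. Let $f_k\to f$ in $L^\infty$. Let $(\rho_k,u_k)$ be weak solutions for $(\A_k,P_k,f_k)$, whose data satisfy
\[
\rho_{0k}\to\rho_0\ \hbox{ and }\ m_{0k}\to m_0\ \hbox{ in }L^1,\qquad E_{0k}\to E_0.
\]
Then a subsequence converges weakly to a pair $(\rho,u)$. If $\rho\in L^2(Q_T)$, which is automatic for $\gamma\ge2$, then $\rho_k\to\rho$ strongly in $L^1(Q_T)$ and $(\rho,u)$ is a weak solution of \eqref{NS}.
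\end{theorem}

\section{Technical lemmas and renormalized solutions}\label{s6}
Unmarked integrals and norms are over $Q_T$, and $\langle g\rangle$ is the mean of $g$ over $\Pi^d$. We write $m=\rho u$ and $D_tg=\partial_tg+\div(gu)-g\div u$. Since $\gamma>d/2$, we may fix $q$ and $p$ with
\begin{equation}\label{pq}
d<q<\infty,\qquad\frac1\gamma+\frac1q<\frac2d,\qquad\frac1p=\frac12+\frac1q.
\end{equation}
Let ${\cal X}$ be the dual of $W^{1,p}(\Pi^d)$, so that ${\cal X}\subset H^{-1}$. Take $1/\ell$ slightly larger than $1/\gamma+1/2-1/d$. By the Sobolev and Rellich theorems,
\begin{equation}\label{mom}
\|m\|_{L^2_tL^\ell_x}\le C\|\rho\|_{L^\infty_tL^\gamma_x}\|u\|_{L^2_tH^1_x},\qquad L^\ell\subset{\cal X}\ \hbox{ compactly}.
\end{equation}

The first lemma is the chain rule of {\sc DiPerna} and {\sc Lions} \cite{DL}.

\begin{lemma}\label{DL}
Let $u\in L^2_tH^1_x$, and let $Z\in L^2(Q_T)$ take values in $\R^n$ or $[0,\infty)^n$. Suppose that $\partial_tZ_i+\div(Z_iu)=R_i\in L^1(Q_T)$. If $\Phi$ is $C^1$ with bounded gradient, then
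\[
\partial_t\Phi(Z)+\div(\Phi(Z)u)=\nabla\Phi(Z)\cdot R+\big(\Phi(Z)-Z\cdot\nabla\Phi(Z)\big)\div u.
\]
If $Z$ has initial value $Z_0\in L^1$, then $\Phi(Z)$ has initial value $\Phi(Z_0)$.
\end{lemma}

A \emph{multiplier of order $j$} is a Fourier multiplier $B$ in $x$ that annihilates constants and whose symbol satisfies $|\partial_\xi^\alpha B|+|\partial_\xi^\alpha\partial_tB|\le C_\alpha|\xi|^{j-|\alpha|}$ for all $\alpha$. For $B$ of order $1$ we use the commutator theorem of {\sc Calder\'on} and {\sc Coifman--Meyer} \cite{Ca,CM}:
\begin{equation}\label{cal}
\|[v,B]g\|_{L^p_x}\le C\|v\|_{H^1_x}\|g\|_{L^q_x}.
\end{equation}
Here and below, constants depend on $B$ only through the $C_\alpha$.

\begin{lemma}\label{transport}
Let $u\in L^2_tH^1_x$, $g\in L^\infty(Q_T)$ and $G=\partial_tg+\div(gu)\in L^2_tL^p_x$. If $B$ has order $-j$ with $j\in\{0,1\}$, then
\[
\|D_tBg\|_{L^2_tW^{j,p}_x}\le C\|G\|_{L^2_tL^p_x}+C\big(1+\|u\|_{L^2_tH^1_x}\big)\|g\|_{L^\infty_tL^q_x}.
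\]
\end{lemma}
\begin{proof}
We have $D_tBg=BG+(\partial_tB)g+[u_i,\partial_iB]g$. For $j=0$, apply \eqref{cal} and the Mikhlin theorem. For $j=1$, use in addition $\nabla[u_i,\partial_iB]g=\nabla u_i\,\partial_iBg+[u_i,\nabla\partial_iB]g$.
\end{proof}

A vector-valued multiplier $B$ of order $-1$ is called \emph{admissible} if $B=\nabla\Delta^{-1}$ or $\div B=0$. In both cases $\div Bg$ is bounded when $g$ is, so it can be paired with an $L^1$ pressure.

\begin{lemma}\label{test}
Let $\rho\in L^\infty_tL^\gamma_x$ and $u\in L^2_tH^1_x$ satisfy $\partial_tm+\div(m\otimes u-S)+\nabla\pi=\rho f$, with $S\in L^2$ and $\pi\in L^1$. Let $g$ be as in Lemma \ref{transport} and compactly supported in $Q_T$. If $B$ is admissible and $\psi=Bg$, then
\begin{equation}\label{tested}
\int(S-\pi\,\Id):\nabla\psi=\int m\cdot D_t\psi+\int\rho f\cdot\psi.
\end{equation}
\end{lemma}
\begin{proof}
The field $\psi^\delta=e^{\delta\Delta}\psi$ is $H^1$ in time with values in smooth functions, so \eqref{tested} holds for it. Let $\delta\to0$. Then $\psi^\delta\to\psi$ in $L^2_tW^{1,q}_x$, and $\div\psi^\delta\to\div\psi$ weakly-$*$ in $L^\infty$. Lemma \ref{transport}, applied to $e^{\delta\Delta}B$, shows that $D_t\psi^\delta\rightharpoonup D_t\psi$ in $L^2_tW^{1,p}_x$. We conclude by \eqref{mom}.
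\end{proof}

\section{Proof of Theorem \ref{stab}}\label{s7}
\subsection{The pressure estimate and the weak limits}
The energy inequality, \eqref{A} and Plancherel's theorem bound $\rho_k^\gamma+\rho_k|u_k|^2$ in $L^\infty_tL^1_x$ and $\nabla u_k$ in $L^2$. The mass stays away from zero, and
$\langle\rho_k\rangle|\langle u_k\rangle|\le\|m_k\|_{L^1_x}+C\|\rho_k\|_{L^\gamma_x}\|\nabla u_k\|_{L^2_x}$.
Hence $u_k$ is bounded in $L^2_tH^1_x$.

We next prove Lions's gain of integrability, without an upper bound on the pressure. Put $\theta=\gamma/q$. Choose $b_n\in{\cal B}$ increasing to $(1+s)^\theta$, with $b_n(0)=1$ and $0\le b_n'\le\theta(1+s)^{\theta-1}$. By \eqref{ren} and Lemma \ref{transport}, the field $\nabla\Delta^{-1}b_n(\rho_k)$ is bounded in $L^\infty_tW^{1,q}_x\subset L^\infty$, and its material derivative is bounded in $L^2_tW^{1,p}_x$. Both bounds are uniform in $n$ and $k$.

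Use \eqref{tested} with $g=\zeta(t)b_n(\rho_k)$, where $\zeta\uparrow1$ on $(0,T)$ and $\|\zeta'\|_{L^1}\le2$. Since $\langle b_n(\rho_k)\rangle\le C$, letting $n\to\infty$ gives
\[
\int P_k(\rho_k)(1+\rho_k)^\theta\le C+C\int P_k(\rho_k).
\]
The last integral is finite. Its part where $(1+\rho_k)^\theta\ge2C$ is absorbed on the left. The rest is bounded because $P_k\to P$ locally uniformly. Thus
\begin{equation}\label{gain}
\int P_k(\rho_k)(1+\rho_k)^{\gamma/q}\le C.
\end{equation}
In particular $P_k(\rho_k)$ is equi-integrable. Since $P_k(\rho_k)-P(\rho_k)\to0$ in measure, the truncations $P^N=\min(P,N)$ satisfy
\begin{equation}\label{trunc}
\lim_{N\to\infty}\limsup_k\|P_k(\rho_k)-P^N(\rho_k)\|_{L^1}=0.
\end{equation}

Extract a subsequence such that $(\rho_k,u_k)\rightharpoonup(\rho,u)$ and $\rho_k$ generates a Young measure $\nu_{t,x}$. We write $\E$, $\Var$ and $\Cov$ for the mean, variance and covariance under $\nu_{t,x}(ds)$. Thus $\rho=\E s$, and $P_k(\rho_k)\rightharpoonup\E P$ in $L^1$.

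By \eqref{mom} and the Aubin--Lions--Simon lemma \cite{Si}, $\rho_k\to\rho$ in $L^2_tH^{-1}_x$, and then $m_k\to m=\rho u$ in $L^2_t{\cal X}$. Consequently $m_k\otimes u_k\to m\otimes u$ in distributions. So $(\rho,u)$ solves \eqref{NS} with $\E P$ in place of $P(\rho)$.

For bounded continuous $b$, introduce the fluctuations
\[
\tilde b_k=b(\rho_k)-\E b,\qquad\tilde P_k=P_k(\rho_k)-\E P,\qquad\tilde S_k=\A_k\nabla(u_k-u),\qquad w_k=\nabla^2\Delta^{-1}:\tilde S_k.
\]
They all tend weakly to zero, and $\tilde S_k$ and $w_k$ are bounded in $L^2$. The uniform closure $\overline{\cal B}$ of ${\cal B}$ is separable. After a further extraction we may therefore define, for every $b\in\overline{\cal B}$,
\[
\Lambda(b)=\hbox{the weak $L^2$ limit of }\ b(\rho_k)\div(u_k-u).
\]

\subsection{The effective flux}
Call a sequence $g_k$ \emph{transported} if it is bounded in $L^\infty$ and $\partial_tg_k+\div(g_ku_k)$ is bounded in $L^2_tL^p_x$. Such a sequence is compact in $L^2_tH^{-1}_x$.

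By \eqref{ren}, $b(\rho_k)$ is transported for $b\in{\cal B}$. The product of a transported sequence with a smooth function is transported. Moreover, by Lemmas \ref{transport} and \ref{DL},
\begin{equation}\label{closure}
g_k\hbox{ transported}\quad\Longrightarrow\quad\tau(B_kg_k)\hbox{ transported},
\end{equation}
whenever the $B_k$ are uniformly of order $0$ and $\tau\in C^1(\R)$ is bounded with bounded derivative.

\begin{lemma}\label{flux}
Let $g_k$ be transported and supported in a fixed compact subset of $Q_T$. Let $B_k$ be uniformly of order $-1$, with $\div B_k=0$ and with symbols that converge for each $\xi$, uniformly in $t$. Then
\begin{equation}\label{fluxid}
\int(w_k-\tilde P_k)\,g_k\to0,\qquad\int\tilde S_k:\nabla B_kg_k\to0.
\end{equation}
\end{lemma}
\begin{proof}
We treat the given $B_k$ and the choice $B_k=\nabla\Delta^{-1}$ together. It suffices to consider a subsequence along which $g_k\to g$ in $L^2_tH^{-1}_x$. Then $\partial_tg+\div(gu)\in L^2_tL^p_x$. Let $B=\lim B_k$, $\psi_k=B_kg_k$ and $\psi=Bg$.

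We have $\psi_k\to\psi$ in $L^2$, and by interpolation in $L^2_tL^\infty_x$. Hence $(\partial_t+u_k\cdot\nabla)\psi_k\to D_t\psi$ in distributions. By Lemma \ref{transport}, this convergence is also weak in $L^2_tW^{1,p}_x$. Since $m_k\to m$ in $L^2_t{\cal X}$, the right side of \eqref{tested} passes to the limit. Using \eqref{tested} for the limit equation as well, we find
\[
\int\big(\A_k\nabla u_k-P_k(\rho_k)\Id\big):\nabla\psi_k\longrightarrow\int(\A\nabla u-\E P\,\Id):\nabla\psi.
\]
The integral of $(\A_k\nabla u-\E P\,\Id):\nabla\psi_k$ has the same limit. Therefore $\int(\tilde S_k-\tilde P_k\Id):\nabla\psi_k\to0$.

When $\div B_k=0$, this is the second claim. When $B_k=\nabla\Delta^{-1}$, it is the first claim up to the term $\int\tilde P_k\langle g_k\rangle$. That term tends to zero, because $\langle g_k\rangle$ converges boundedly in measure and $\tilde P_k\rightharpoonup0$ in $L^1$.
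\end{proof}

\subsection{The coupling with the pressure law}
\begin{lemma}\label{coupling}
We have $\Var P\in L^1(Q_T)$. There are $c,C>0$ such that, for every $b\in\overline{\cal B}$ and almost everywhere,
\begin{equation}\label{key}
|\Lambda(b)|\le C\sqrt{\Var P\,\Var b},\qquad\Lambda(b)\ge c\Var b-C\Var(P-b).
\end{equation}
\end{lemma}
\begin{proof}
\emph{First step: the variance of the pressure.} Take $g_k=\zeta(t)b(\rho_k)$ in \eqref{fluxid}, with $b\in{\cal B}$ and a cutoff $0\le\zeta\le1$. By \eqref{trunc},
\[
\int\zeta\Cov(P,b)=\lim_k\int\zeta\,w_k\tilde b_k\le C\Big(\int\zeta\Var b\Big)^{1/2}.
\]
By dominated convergence this extends to $\zeta=1$ and $b=P^N$. Since $P^N$ is a nondecreasing $1$-Lipschitz function of $P$, we have $\Cov(P,P^N)\ge\Var P^N$. Hence $\int\Var P^N\le C^2$, and monotone convergence gives $\Var P\in L^1$.

\smallskip
\emph{Second step: a formula for $\Lambda$.} Let $A_k(t,\xi)$ be the matrix symbol of $-\div(\A_k\nabla\,\cdot)$. Let $T_k$ be the multiplier with symbol $-iA_k^{-T}\xi$. It is uniformly of order $-1$, and for $v\in H^1$ and $g\in L^2$,
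\[
\int_{\Pi^d}\A_k\nabla v:\nabla T_kg=\int_{\Pi^d}g\div v.
\]
The operator $\K_k=\div T_k$ has the real, even symbol $\xi\cdot A_k^{-T}\xi=\eta\cdot A_k\eta$, where $\eta=A_k^{-T}\xi$. By \eqref{A}, this symbol lies between two positive constants $c_0$ and $C_0$.

Write $T_k=B_k+\nabla\Delta^{-1}\K_k$, so that $\div B_k=0$. Fix $b\in{\cal B}$ and $\varphi\in C_c^\infty(Q_T)$. Take $v=u_k-u$ and $g=\varphi^2b(\rho_k)$, and use the second limit in \eqref{fluxid}:
\[
\int\varphi^2\Lambda(b)=\lim_k\int w_k\K_k(\varphi^2b(\rho_k))=\lim_k\int w_k\K_k(\varphi^2\tilde b_k).
\]
The commutator $[\varphi,\K_k]$ is bounded from $H^{-1}$ to $L^2$ uniformly in $k$, and $\tilde b_k\to0$ in $L^2_tH^{-1}_x$. Hence
\begin{equation}\label{Lam}
\int\varphi^2\Lambda(b)=\lim_k\int\varphi\,w_k\,\K_k(\varphi\tilde b_k).
\end{equation}

\smallskip
\emph{Third step: replacing $w_k$ by a function of the density.} We claim that for every bounded continuous $a$,
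\begin{equation}\label{claim}
\limsup_k\Big|\int\varphi(w_k-\tilde a_k)\K_k(\varphi\tilde b_k)\Big|
\le C_0\Big(\int\varphi^2\Var(P-a)\Big)^{1/2}\Big(\int\varphi^2\Var b\Big)^{1/2}.
\end{equation}
Put $h_k=\K_k(\varphi b(\rho_k))$, and let $h$ be the strong $L^2$ limit of $\K_k(\varphi\E b)$. Then $\K_k(\varphi\tilde b_k)-(h_k-h)\to0$ in $L^2$, and
\[
\limsup_k\|h_k-h\|_{L^2}^2\le C_0^2\int\varphi^2\Var b.
\]
Let $\tau_M$ be smooth, bounded, $1$-Lipschitz and equal to the identity on $[-M,M]$. Set $z_k=\tau_M(h_k)-\tau_M(h)$. The sequence $h_k$ is bounded in $L^4$, and $w_k-\tilde a_k$ is bounded in $L^2$. So replacing $h_k-h$ by $z_k$ changes the integral in \eqref{claim} by $O(1/M)$, uniformly in $k$.

By \eqref{closure}, $\varphi\tau_M(h_k)$ is transported, and $\varphi\tau_M(h)$ is a fixed bounded function. The first limit in \eqref{fluxid} therefore gives
\[
\int\varphi(w_k-\tilde a_k)z_k=\int\varphi(\tilde P_k-\tilde a_k)z_k+o(1).
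\]
Since $z_k$ is bounded in $L^\infty$, \eqref{trunc} lets us replace $\tilde P_k$ by the fluctuation of $P^N$, with an error that vanishes as $k\to\infty$ and then $N\to\infty$. By Cauchy--Schwarz and $|z_k|\le|h_k-h|$, the upper limit of the resulting integral is at most, in absolute value,
\[
C_0\Big(\int\varphi^2\Var(P^N-a)\Big)^{1/2}\Big(\int\varphi^2\Var b\Big)^{1/2}.
\]
Let $N\to\infty$, using $\Var(P^N-a)\le2\Var P+2\Var a$, and then $M\to\infty$. This proves \eqref{claim}.

\smallskip
\emph{Fourth step: conclusion.} With $a=0$, \eqref{Lam} and \eqref{claim} give the first inequality in \eqref{key} at Lebesgue points. Now take $a=b$. Since $\langle\varphi\tilde b_k\rangle\to0$ in $L^2_t$,
\[
\liminf_k\int\varphi\tilde b_k\,\K_k(\varphi\tilde b_k)\ge c_0\int\varphi^2\Var b.
\]
Together with \eqref{Lam}, \eqref{claim} and Young's inequality, this gives the second inequality. Both extend to $\overline{\cal B}$ by uniform approximation.
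\end{proof}

\subsection{The two entropies}
From now on $\rho\in L^2(Q_T)$. Let $\eta\in C^1([0,\infty))$ be affine for large $s$, and put $Q=s\eta'-\eta\in\overline{\cal B}$. Passing to the limit in \eqref{ren} and in the continuity equation gives
\begin{equation}\label{ent}
\partial_t\E\eta+\div(u\,\E\eta)=-\E Q\,\div u-\Lambda(Q),\qquad\E\eta|_{t=0}=\eta(\rho_0).
\end{equation}

Fix $L\ge4$ and let $\omega$ be an Osgood modulus of $P$ on $[1/(2L),2L]$. Replacing $\omega(y)$ by $y+\int_1^2\omega(zy)\,dz$, we may assume that $\omega\in C^1(0,\infty)$ and $\omega(y)\ge y$.

Let $\phi$ be smooth and nonincreasing, with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. For $N\ge4L$, split the pressure as
\[
P=P^\flat+Q_2+P^\sharp,\qquad P^\flat=P\,\phi\Big(\frac s{2L}\Big),\qquad P^\sharp=P\,\Big(1-\phi\Big(\frac sN\Big)\Big).
\]
Then $Q_2\ge0$ is compactly supported and vanishes on $[0,2L]$. We choose the two entropies as follows.
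\begin{itemize}
\item $\eta_1$ is convex, with $\eta_1''\in C_c^\infty(0,\infty)$ and $\eta_1''=1$ on $[1/(2L),2L]$. We put $Q_1=s\eta_1'-\eta_1$.
\item $\eta_2(s)=s\int_0^sQ_2(z)z^{-2}dz$, so that $s\eta_2'-\eta_2=Q_2$.
\end{itemize}
The functions $D_1=\E\eta_1-\eta_1(\rho)$ and $D_2=\E\eta_2$ are nonnegative and lie in $L^2$. By \eqref{ent} and Lemma \ref{DL}, they satisfy $\partial_tD_i+\div(D_iu)=R_i$, where
\[
R_1=-(\E Q_1-Q_1(\rho))\div u-\Lambda(Q_1),\qquad R_2=-\E Q_2\,\div u-\Lambda(Q_2).
\]
Let $\Omega=\{(t,x):1/L\le\rho\le L\}$ and $e_N=\E[P^2{\bf1}_{s>N}]$.

\begin{lemma}\label{sources}
We have $e_N\to0$ in $L^1(\Omega)$ as $N\to\infty$. At almost every point of $\Omega$, and for every $y>0$ with $D_1\le Ly^2$,
\begin{equation}\label{R}
\frac{R_1}{y\,\omega(y)}+\frac{R_2}{\omega(y)^2}\le C_L\Big(1+|\div u|^2+\frac{e_N}{y^2}\Big),
\end{equation}
where $C_L$ does not depend on $N$ or $y$.
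\end{lemma}
\begin{proof}
In this proof constants may depend on $L$. On $\Omega$, Markov's inequality gives $\nu(s>2L)\le1/2$. Since $P$ is bounded on $[0,2L]$, it follows that $\E P^2\le C(1+\Var P)$. The first claim follows by dominated convergence. Setting $\Gamma=\E Q_2^2$, we also get
\begin{equation}\label{tail}
(\E Q_2)^2\le\nu(s>2L)\,\Gamma,\qquad\Var Q_2\ge\Gamma/2.
\end{equation}

By the choice of $\eta_1$, $D_1\ge c\,\E\min(|s-\rho|^2,|s-\rho|)$ on $\Omega$. Put $X=\min(|s-\rho|,1)$. Taylor's formula and $\E s=\rho$ then yield
\begin{equation}\label{small}
\E X^2+\nu(s>2L)+\Var Q_1+|\E Q_1-Q_1(\rho)|\le CD_1\le Cy^2.
\end{equation}
For all $s\ge0$ we have $|P^\flat(s)-P^\flat(\rho)|\le C\omega(X)$. By concavity, $\omega(X)\le\omega(y)(1+X/y)$. Hence $\Var P^\flat\le C\omega(y)^2$. Also $\Var P^\sharp\le e_N$.

Apply the first inequality of \eqref{key} to $Q_1$ and the second to $Q_2$. With \eqref{tail} and \eqref{small}, we obtain
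\begin{align*}
R_1&\le Cy^2|\div u|+Cy\big(\omega(y)+\sqrt\Gamma+\sqrt{e_N}\big),\\
R_2&\le Cy\sqrt\Gamma\,|\div u|-c\,\Gamma+C\omega(y)^2+Ce_N.
\end{align*}
Put $z=\sqrt\Gamma/\omega(y)$. Since $y\le\omega(y)$, the left side of \eqref{R} is at most
\[
-cz^2+C(1+|\div u|)(1+z)+Ce_N/y^2.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Conclusion of the proof}
Let $0<\delta<\delta_0$. For $d_1,d_2\ge0$, define $y=y(d_1,d_2)\ge\delta$ by
\[
\frac{d_1+\delta^2}{y^2}+\frac{d_2}{y\,\omega(y)}=1.
\]
The left side is strictly decreasing in $y$, so $y$ is well defined. We have $y^2\ge d_1$, $y(0,0)=\delta$, and $y\to\infty$ as $d_1+d_2\to\infty$. Since $0\le y\omega'(y)\le\omega(y)$, implicit differentiation shows that $y$ is $C^1$ and
\begin{equation}\label{dy}
\partial_1y=\frac1{\lambda y},\qquad\partial_2y=\frac1{\lambda\,\omega(y)},\qquad\hbox{with the same }\lambda=\lambda(d_1,d_2)\in[1,2].
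\end{equation}

Choose $\beta\in C^1$ with $\beta(0)=0$, $0\le\beta'\le2$ and $\beta=1$ on $[1,\infty)$. Choose a smooth $0\le\chi\le1$ supported in $[1/L,L]$, equal to $1$ on $[2/L,L/2]$, with $|s\chi'(s)|\le4$. Set
\[
I_\delta=\int_\delta^{\delta_0}\frac{dz}{\omega(z)},\qquad
\Psi(d_1,d_2)=\beta\Big(\frac1{I_\delta}\int_\delta^{y(d_1,d_2)}\frac{dz}{\omega(z)}\Big),\qquad
\Phi=\rho\,\chi(\rho)\,\Psi\Big(\frac{D_1}\rho,\frac{D_2}\rho\Big).
\]
Since $\Psi=1$ outside a compact set, $\Phi$ is a $C^1$ function of $(\rho,D_1,D_2)\in[0,\infty)^3$ with bounded gradient. It vanishes at $t=0$, because $D_1|_{t=0}=0$ and $\eta_2=0$ on $[0,L]$. Lemma \ref{DL} gives
\[
\partial_t\Phi+\div(\Phi u)=\chi(\rho)\,(R_1\partial_1\Psi+R_2\partial_2\Psi)-\rho^2\chi'(\rho)\,\Psi\div u.
\]
By \eqref{dy}, $R_1\partial_1\Psi+R_2\partial_2\Psi$ is the left side of \eqref{R} multiplied by a number in $[0,2/I_\delta]$. The condition $D_1\le Ly^2$ holds on $\Omega$. Hence, for almost every $t$,
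\[
\int_{\Pi^d}\Phi(t)\,dx\le\frac{2C_L}{I_\delta}\int_\Omega\Big(1+|\div u|^2+\frac{e_N}{\delta^2}\Big)+r_L,\qquad
r_L=4\int_{\{\rho\notin[2/L,L/2]\}}\rho\,|\div u|.
\]
We have $\Psi=1$ where $D_1\ge\delta_0^2\rho$. So the left side dominates $\int_{\Pi^d}\rho\chi(\rho){\bf1}_{D_1\ge\delta_0^2\rho}$, which depends on neither $N$ nor $\delta$.

Let $N\to\infty$, then $\delta\to0$, then $\delta_0\to0$. The Osgood condition says precisely that $I_\delta\to\infty$. On $\Omega$, $D_1$ vanishes only where $\nu$ is a Dirac mass. Therefore
\[
\int\rho\,{\bf1}_{\{2/L\le\rho\le L/2\}}\,{\bf1}_{\{\nu\ne\delta_\rho\}}\le T\,r_L.
\]
Since $\rho\div u\in L^1$, we have $r_L\to0$ as $L\to\infty$. So $\nu=\delta_\rho$ almost everywhere on $\{\rho>0\}$. This also holds on $\{\rho=0\}$, where $\nu$ has mean zero.

It follows that $\rho_k\to\rho$ in $L^1$ and $\E P=P(\rho)$. Lemma \ref{DL} gives \eqref{ren}. Finally, the energy inequality passes to the limit. The kinetic energy converges in distributions, and Fatou's lemma applies to $W_k(\rho_k)$. The dissipation is a sum over Fourier modes of nonnegative quadratic forms with convergent coefficients, so it is weakly lower semicontinuous. \qed

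\section{Proof of Theorem \ref{main}: approximate sequences}\label{s8}
\subsection{The approximate systems}
Take $\eps_k=1/k$ in \eqref{Ak}. Choose smooth pressures $P_k$ with
\[
P_k\ge P\hbox{ on }[0,k+1],\qquad P_k\le P+1/k\hbox{ on }[0,k],\qquad P_k\ge s^\gamma\hbox{ on }[k+1,\infty),
\]
and $P_k(s)=s^{\gamma+d+1}$ for large $s$. They satisfy \eqref{P2} uniformly in $k$, and $|W_k-W|\le(1+s)/k$ on $[0,k]$.

Since $W$ is nondecreasing on $[1,\infty)$, truncation and mollification give smooth densities $0<\rho_{0k}\le k$ with $\rho_{0k}\to\rho_0$ and $W_k(\rho_{0k})\to W(\rho_0)$ in $L^1$. Choose smooth $u_{0k}$ with $\sqrt{\rho_{0k}}\,u_{0k}\to m_0/\sqrt{\rho_0}$ in $L^2$.

For fixed $k$, the viscous operator is elliptic, and it is the sum of an isotropic operator and a convolution with a smooth kernel. The pressure is smooth and is eventually a power with exponent larger than $d$. Such a system has a weak solution $(\rho_k,u_k)$ by the Lions--Feireisl scheme; the convolution term is included in \cite[Section 9.1]{BJ}. For each $k$, $\rho_k\in L^\infty_tL^3_x$.

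By Theorem \ref{stab}, it remains to bound $\rho_k$ in $L^2(Q_T)$. For $\gamma\ge2$, which covers $d\ge4$, the energy does this. For $d=2$ and $3/2<\gamma<2$, take $q=2\gamma$ in \eqref{pq}; then \eqref{gain} bounds $\rho_k$ in $L^{\gamma+1/2}$. The case $d=3$, $12/7<\gamma<2$, needs another test function.

\subsection{A monotone test field}
The following field is due to {\sc Hong}, {\sc Peng} and {\sc Zhu} \cite{HPZ}, who built on Serre's compensated integrability \cite{Se2} and on barycentric transport \cite{ABC,GJ}. We give a short proof through the dual problem.

\begin{lemma}\label{field}
Let $0\le\rho\in L^\infty_tL^3_x$ and $u\in L^2_tH^1_x$ solve the continuity equation on $(0,T)\times\Pi^3$, with $\rho|u|^2\in L^\infty_tL^1_x$. Let $M>0$, $K>1$ and $\sigma=(\rho+M)/(\langle\rho\rangle+M)$. There is a periodic field $V$, bounded by an absolute constant and with $\partial_tV\in L^2$, such that $H=\Id+\nabla V$ is symmetric and
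\begin{itemize}
\item[i)] $0\le H\le K\,\Id$, and almost everywhere either $\det H\ge\sigma$ or $K$ is an eigenvalue of $H$;
\item[ii)] $\int_{\Pi^3}(m\cdot\partial_tV+\rho u\otimes u:H)\,dx\ge0$ for almost every $t$.
\end{itemize}
\end{lemma}
\begin{proof}
Let ${\cal C}$ be the set of $F:\R^3\to\R$ such that $F-|y|^2/2$ is periodic and $F-|y|^2/(2K)$ is convex. This set is convex, and compact modulo constants. Denote the Legendre transform by $F^*$, and let $F_t\in{\cal C}$ minimize
\[
\int_{\Pi^3}\Big(F^*(x)-\frac{|x|^2}2\Big)\sigma(t,x)\,dx+\int_{\Pi^3}\Big(F(y)-\frac{|y|^2}2\Big)dy.
\]
Put ${\cal T}_t=\nabla F_t^*$ and $V={\cal T}_t-x$. Then $0\le H\le K\,\Id$. Moreover $V$ is the gradient of a periodic function with Hessian at least $-\Id$, so it is bounded by an absolute constant. Differentiating along segments of ${\cal C}$ gives
\begin{equation}\label{VI}
\int_{\Pi^3}(F-F_t)({\cal T}_t(x))\,\sigma(t,x)\,dx\le\int_{\Pi^3}(F-F_t)\,dy\qquad\hbox{for all }F\in{\cal C}.
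\end{equation}

\emph{Point i).} Fix $t$, put $v=F_t-|y|^2/(2K)$, and let $U$ be the set where $H$ exists and $H<K\,\Id$. For $x\in U$, Legendre duality shows that $v$ grows quadratically above a supporting plane near ${\cal T}_t(x)$. By convexity, that plane touches $v$ at this point only.

For a continuous periodic $h\ge0$, let $v_\eps$ be the convex envelope of $v+\eps h$. Then $0\le v_\eps-v\le\eps h$. By the touching property, $(v_\eps-v)/\eps\to h$ on ${\cal T}_t(U)$. Taking $F=v_\eps+|y|^2/(2K)$ in \eqref{VI} and using Fatou's lemma, we get $\int_Uh({\cal T}_t)\,\sigma\le\int_{\Pi^3}h$. By the area formula, every compact $E\subset U$ satisfies
\[
\int_E\sigma\le|{\cal T}_t(E)|\le\int_E\det H.
\]
This proves i).

\emph{Point ii).} The superposition principle \cite[Theorem 8.2.1]{AGS} represents $\rho$ by a measure on integral curves of $u$, which we lift to $\R^3$. Add the constant curves with weight $M\,dx$ and normalize. This gives a random path $X_t$, Lipschitz in mean square, whose law modulo ${\mathbb Z}^3$ is $\sigma(t)$. Denote the expectation by ${\bf E}$, and put $Y_t={\cal T}_t(X_t)$.

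For $h=F_s-F_t$, \eqref{VI} at the times $t$ and $s$ gives ${\bf E}h(Y_t)\le\langle h\rangle\le{\bf E}h(Y_s)$. Since $X_t\in\partial F_t(Y_t)$ and $X_s\in\partial F_s(Y_s)$, strong convexity gives
\[
h(Y_t)-h(Y_s)\ge K^{-1}|Y_t-Y_s|^2-(X_t-X_s)\cdot(Y_t-Y_s).
\]
Hence ${\bf E}|Y_t-Y_s|^2\le K\,{\bf E}\,(X_t-X_s)\cdot(Y_t-Y_s)$. So $Y$ is Lipschitz in mean square and ${\bf E}\,\dot X\cdot\dot Y\ge0$.

The constant curves show that $\partial_tV\in L^\infty_tL^2_x$. On the integral curves, $\dot Y=(\partial_tV+Hu)(t,X_t)$. This follows by mollifying $V$, since $\rho\in L^2$ and $\rho u\in L^1$. Point ii) is then the inequality ${\bf E}\,\dot X\cdot\dot Y\ge0$.
\end{proof}

\subsection{Square integrability in dimension three}
We drop the index $k$; all constants below are independent of it. Take $M\ge\max(3,\langle\rho\rangle)$ and $K=M^2$ in Lemma \ref{field}. The large background $M$ will keep $H$ close to $\Id$ in $L^2$. We claim that, almost everywhere,
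\begin{equation}\label{entropyH}
|H-\Id|^2\le9KJ,\qquad J=\tr H-3-(\sigma-1)+(\sigma-1)^2.
\end{equation}
If $K$ is an eigenvalue of $H$, then $J\ge K-13/4\ge K/3$ and $|H-\Id|^2\le3K^2$.

Otherwise $\det H\ge\sigma\ge1/2$, so $\log\det H\ge(\sigma-1)-(\sigma-1)^2$. Hence $J\ge\tr H-3-\log\det H$. Summing the inequality $(z-1)^2\le2K(z-1-\log z)$, valid for $0<z\le K$, over the eigenvalues proves \eqref{entropyH}.

Since $\langle\tr H\rangle=3$ and $\langle\sigma\rangle=1$, integration of \eqref{entropyH} yields
\[
\|H-\Id\|_{L^2}^2\le9K\|\sigma-1\|_{L^2}^2\le9\|\rho\|_{L^2}^2.
\]
Test the momentum equation with $\zeta(t)V$, where $\zeta\uparrow1$ and $\|\zeta'\|_{L^1}\le2$. This is legitimate because $m$ and $\partial_tV$ are in $L^2$ and $\nabla V$ is bounded. By ii), the energy bounds and \eqref{gain},
\[
\int P(\rho)\tr H\le C+\int\big(3P(\rho)+\rho|u|^2\big)+C\|\nabla u\|_{L^2}\|H-\Id\|_{L^2}\le C(1+\|\rho\|_{L^2}).
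\]
By i), $\tr H\ge\min(K,3\sigma^{1/3})$, which equals $M^2$ where $\rho\ge M^7$. Put $R=M^7$ and use \eqref{P2}. For all large $R$ we obtain
\[
\int_{\{\rho\ge R\}}\rho^\gamma\le CR^{-2/7}(1+\|\rho\|_{L^2}).
\]
Multiply by $R^{2-\gamma}$ and sum over dyadic $R$. The series converges because $\gamma>12/7$. Thus $\|\rho\|_{L^2}^2\le C(1+\|\rho\|_{L^2})$. This norm is finite for each $k$, so it is bounded uniformly in $k$. Theorem \ref{main} now follows from Theorem \ref{stab}. \qed

\section{Optimality of the Osgood condition: proof of Theorem \ref{sharp}}\label{s9}
We use one-dimensional layered flows of the kind studied by {\sc D.~Serre} \cite{Se1}. Put $o(a)=(1-2a)\omega(a)$ for $0\le a\le1/2$. Define
\[
P(1/v)=\omega(1)+\operatorname{sgn}(v-1)\,o(|v-1|)\qquad\hbox{for }|v-1|\le1/2.
\]
Extend $P$ by $\omega(1)$ on $[0,2/3]$ and by $\omega(1)+(s-2)^\gamma$ on $[2,\infty)$. This pressure has the required growth and modulus.

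For $k\ge3$, let $a=a_k$ solve
\begin{equation}\label{ode}
2\dot a=(1-a^2)\,o(a),\qquad a(0)=1/k.
\end{equation}
Then $1/k\le a_k<1/2$. Since $o$ is Lipschitz on $[1/k,1/2]$, $\ddot a_k$ is bounded for each $k$. Since $\omega$ is not Osgood, the relation
\[
\int_0^{a_*(t)}\frac{2\,dz}{(1-z^2)\,o(z)}=t
\]
defines $a_*(t)>0$ for $t>0$, and $a_k\ge a_*$ for every $k$.

For an integer $n$, let $\varsigma(y)=\operatorname{sgn}\sin(2\pi ny)$ and $\Sigma(y)=\int_0^y\varsigma$, so that $|\Sigma|\le1/n$. At the point $x_1=y+a(t)\Sigma(y)$, define
\[
\rho_k=\frac1{1+a\,\varsigma(y)},\qquad u_k=\dot a\,\Sigma(y)\,e_1,\qquad f_k=\ddot a\,\Sigma(y)\,e_1.
\]
The velocity is Lipschitz and $y$ is the mass coordinate. So the continuity equation and \eqref{ren} hold, and $D_tu_k=f_k$.

On the layers $\varsigma=\pm1$, the normal stress is
\[
2\div u_k-P(\rho_k)=\pm\frac{2\dot a}{1\pm a}-\omega(1)\mp o(a).
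\]
By \eqref{ode} the two values agree. The normal stress is therefore constant in $x$, which gives the momentum equation and the energy equality.

Choose $n=n_k\ge k$ so large that $|u_k|+|f_k|\le1/k$. The initial data and the forces then converge as stated, and $\rho_k\rightharpoonup1$. However, $|\rho_k(t,x)-1|\ge\frac23a_*(t)$ almost everywhere. So no subsequence converges strongly. \qed

\end{document}
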